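\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Alt}{\mathfrak{A}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
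\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Finite groups of diffeomorphisms of rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be the smooth $4$-manifold underlying a rational surface. Every finite group is a group of mapping classes of some such $M$. We prove that the groups that lift to $\Diff(M)$ satisfy Serre's theorem on the plane Cremona group: each has a normal abelian subgroup on two generators whose index is bounded by an absolute constant. The same holds for all closed, simply connected $4$-manifolds admitting a symplectic form, with a constant depending only on $b^+$. We also show that the nonabelian finite simple groups acting smoothly on rational surfaces are $\Alt_5$, $\Alt_6$ and $\PSL_2(7)$, as in the Cremona group, with the one possible exception of $\Alt_7$, which does not act on any del Pezzo surface. Both theorems fail for homeomorphisms: for infinitely many primes $p$, the group $\PSL_2(p)$ acts locally linearly on a rational surface.
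\end{abstract}

\section{Introduction}

Let $M$ be a closed, oriented, smooth manifold and let $\Mod(M)=\pi_0(\Homeo^+(M))$. A finite subgroup of $\Mod(M)$ is \emph{realizable} if it is the isomorphic image of a subgroup of $\Diff^+(M)$. The \emph{smooth Nielsen realization problem} is to find the realizable subgroups. In dimension $2$ all finite subgroups are realizable, and they are realized by complex automorphisms (Kerckhoff \cite{kerckhoff}). In dimension $4$ this is false, and one asks how far complex geometry still governs the answer.

We study this question for the \emph{rational manifolds}
\[
M_n=\CP^2\#n\overline{\CP^2}\quad(n\geq0)\qquad\text{and}\qquad S^2\times S^2 .
\]
Those with $b_2\leq 9$ are the \emph{del Pezzo manifolds}. Lee \cite{lee} solved the problem for $b_2\leq3$ and for the maximal finite subgroups of $\Mod(M_3)$. In these cases every realizable group is assembled from holomorphic and antiholomorphic actions.

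For large $n$ the first question is which abstract groups can be realizable at all. Permuting the summands $\overline{\CP^2}$ embeds any finite group into the image of $\Diff^+(M_n)\to\Mod(M_n)$ for large $n$, so the mapping class groups themselves impose no restriction. Any orientation-preserving effective action becomes faithful on homology after blowing up a free orbit. The question is therefore the same as asking which finite groups act smoothly on some rational manifold.

The groups that act holomorphically on some rational surface are the finite subgroups of the plane Cremona group $\Cr_2(\C)$ (see \cite{DI}). Serre \cite[Theorem 5.3]{serre} proved that each has a normal abelian subgroup of rank at most $2$ and bounded index. The nonabelian simple ones are the alternating groups $\Alt_5$, $\Alt_6$ and the group $\PSL_2(7)$. Both facts come from the equivariant minimal model program, which is not available for smooth actions. The purpose of this paper is to prove smooth versions of them.

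\bigskip
\noindent
{\bf Main results.} Our first theorem applies well beyond rational manifolds. The groups in it are not assumed to preserve any structure or to act trivially on homology.

\begin{thm}[\bf Uniform Jordan theorem]\label{thm:jordan}
For each $b\geq1$ there is a constant $J(b)$ with the following property. Let $M$ be a closed, simply connected $4$-manifold that admits a symplectic form, with $b^+(M)\leq b$ in the symplectic orientation. Then every finite subgroup of $\Diff(M)$ has a normal abelian subgroup that is generated by two elements and has index at most $J(b)$.

In particular, the single constant $J(1)$ works for all rational manifolds.
\end{thm}

Two generators are needed, since every rational manifold has an effective action of a $2$-torus. The dependence on $b$ is also needed, since every finite group acts on some simply connected projective surface. Next we turn to simple groups.

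\begin{thm}[\bf Simple groups]\label{thm:simple}
Let $M$ be a rational manifold and let $G\leq\Diff(M)$ be a nonabelian finite simple group. Then $G$ is isomorphic to $\Alt_5$, $\Alt_6$, $\PSL_2(7)$ or $\Alt_7$. If $G\cong\Alt_7$ then $M=M_n$ with $n\geq21$, and $G$ preserves no isomorphism class of $\mathrm{spin}^c$ structures.
\end{thm}

The first three groups act on $\CP^2$, so they are exactly the nonabelian simple groups that act on del Pezzo manifolds. For several classes of groups, the smooth and birational answers thus agree exactly.

\begin{cor}[\bf Smooth versus birational]\label{cor:cremona}
Let $G$ be a finite group of one of the following kinds:
\begin{enumerate}
\item a group of order prime to $6$;
\item a group $\Z/p\rtimes\Z/m$, with $p$ prime and $\Z/m$ acting faithfully;
\item a nonabelian simple group other than $\Alt_7$.
\end{enumerate}
Then $G$ is isomorphic to a realizable subgroup of $\Mod(M)$ for some rational manifold $M$ if and only if $G$ embeds in $\Cr_2(\C)$. This happens exactly when, respectively, $G$ is abelian and generated by two elements; $m\in\{1,2,3,4,6\}$; or $G$ is one of $\Alt_5$, $\Alt_6$, $\PSL_2(7)$.
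\end{cor}

Gauge theory enters the proofs through the action of $\Diff(M)$ on homology. Our last theorem shows that some such input is necessary: the analogues of Theorems \ref{thm:jordan} and \ref{thm:simple} for locally linear actions are false.

\begin{thm}[\bf Topological but not smooth]\label{thm:top}
For every prime $p\equiv11\pmod{12}$ there are an integer $n$ and a subgroup of $\Mod(M_n)$ isomorphic to $\PSL_2(p)$ that lifts to a locally linear action on $M_n$.
\end{thm}

\begin{rmk}
We do not know whether $\Alt_7$ acts smoothly on some $M_n$. We also do not know the best value of $J(1)$; the best constant for $\Cr_2(\C)$ is $7200$ (Yasinsky \cite{yasinsky}). Our results concern the isomorphism types of realizable groups, and do not list their conjugacy classes in $\Mod(M)$. Theorems \ref{thm:jordan} and \ref{thm:simple} both depend on the classification of finite simple groups.
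\end{rmk}

\bigskip
\noindent
{\bf Related work.} After \cite{lee}, Nielsen realization on del Pezzo manifolds was studied for involutions by Lee \cite{lee2} and for irreducible cyclic groups by Lee--Lewis--Raman \cite{LLR}. Our use of parabolic subgroups in Section \ref{sec:mcg} follows these papers. Baraglia \cite{baraglia} found nonrealizable copies of $(\Z/2)^4$ on connected sums with projective planes, and Pesikoff \cite{pesikoff} showed that random subgroups are not realizable on $\#n\CP^2$. The problem for K3 surfaces was taken up by Farb--Looijenga \cite{FL}.

Mundet i Riera \cite{mundet} proved a Jordan theorem for $\Diff(M)$ whenever $\chi(M)\neq0$, and Mundet i Riera--S\'aez-Calvo \cite{MS} treated arbitrary closed $4$-manifolds. Their constants depend on $M$; in \cite{mundet} they depend on $H^*(M;\Z)$, through a bound on the number of components of a fixed set. No such bound holds uniformly for the manifolds $M_n$. Chen--Li--Wu \cite{CLW} carried much of the theory of rational $G$-surfaces over to actions that preserve a symplectic form.

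Homologically trivial actions are well understood. Hambleton--Lee \cite{HL} and Wilczy\'nski \cite{wilczynski} determined the groups that act in this way on $\CP^2$, McCooey \cite{mccooey} treated $b_2\geq3$, and Mecchia--Zimmermann \cite{MZ} showed that the only nonabelian simple groups that occur on simply connected $4$-manifolds are $\Alt_5$, $\Alt_6$ and $\PSL_2(7)$. Our trace formula (Proposition \ref{prop:trace}) refines Edmonds' computation of the homology of a fixed set \cite{edmonds} by keeping track of the normalizer. It uses Carlson's shifted cyclic subgroups \cite{carlson}. The idea of realizing fixed point data by means of Freedman's theory, which underlies Theorem \ref{thm:top}, is that of Edmonds--Ewing \cite{EE} for cyclic groups of prime order.

\bigskip
\noindent
{\bf Outline of paper.} Section \ref{sec:mcg} shows that, away from the prime $2$, the module $H^2(M;\Z)$ is the sum of a module of bounded rank and a signed permutation module. This substitutes for a minimal model. Section \ref{sec:actions} proves fixed point theorems that do not depend on the size of the second summand. In Section \ref{sec:proofs} we prove Theorem \ref{thm:jordan} (Subsection \ref{sec:jordan}), Theorem \ref{thm:simple} and Corollary \ref{cor:cremona} (Subsection \ref{sec:simple}), and Theorem \ref{thm:top} (Subsection \ref{sec:top}).

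\section{Mapping class groups of rational and symplectic manifolds}\label{sec:mcg}

From now on $M$ is a closed, oriented, simply connected, smooth $4$-manifold. We write $\Lambda=H^2(M;\Z)\cong H_2(M;\Z)$ for its intersection lattice.

\subsection{Cores}

A \emph{signed permutation module} for a group $G$ is a $\Z[G]$-module with a $\Z$-basis $\{e_i\}$ such that $G$ permutes the set $\{\pm e_i\}$. An example is the lattice $m\langle-1\rangle$ with any action by isometries.

\begin{defn}
Let $G\leq\Diff^+(M)$ be finite. A \emph{core} for $G$ is a nondegenerate $G$-invariant sublattice $L\subseteq\Lambda$ with $L^\perp$ negative definite, together with a signed permutation module $D$ and an isomorphism of $G$-modules
\[
\Lambda\otimes\Z[\tfrac12]\cong(L\oplus D)\otimes\Z[\tfrac12].
\]
The group $G$ is \emph{$H^+$-trivial} if it fixes pointwise a maximal positive definite subspace of $\Lambda\otimes\R$.
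\end{defn}

A core for $G$ is a core for each of its subgroups. A group acting trivially on a core is $H^+$-trivial. If $b^+=1$ then, by averaging, $G$ is $H^+$-trivial exactly when it preserves each of the two components of the positive cone.

\begin{lem}\label{lem:symplectic}
If $M$ is symplectic and not rational, then every finite subgroup of $\Diff^+(M)$ has a core of rank at most $6b^+(M)+4$.
\end{lem}
\begin{proof}
Write $M=N\#m\overline{\CP^2}$ with $N$ a minimal symplectic manifold. As $M$ is simply connected, it is not ruled. By a theorem of T.-J. Li \cite{li}, the only classes represented by smoothly embedded spheres of square $-1$ are the generators of the $m$ summands $\overline{\CP^2}$. Hence $\Diff^+(M)$ preserves the splitting $\Lambda=H^2(N;\Z)\oplus m\langle-1\rangle$, and $H^2(N;\Z)$ is a core. By Taubes \cite{taubes} and Liu \cite{liu}, $c_1^2(N)=4+5b^+(N)-b^-(N)\geq0$. This bounds the rank.
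\end{proof}

\subsection{Coxeter theory}

Let $n\geq3$ and let $H,E_1,\dots,E_n$ be the standard basis of $\Lambda=H^2(M_n;\Z)$. Put
\[
\alpha_0=H-E_1-E_2-E_3,\qquad \alpha_i=E_i-E_{i+1}\quad(1\leq i<n),\qquad\alpha_n=E_n,
\]
and let $W$ be the group generated by the reflections in $\alpha_0,\dots,\alpha_n$. The next theorem is due to Wall \cite{wall} for $n\leq9$. For larger $n$ it rests on the work of Friedman--Morgan \cite{FM}, with generators given by Li--Li \cite{LL}.

\begin{thm}\label{thm:FM}
The image of $\Diff^+(M_n)$ in $\OO(\Lambda)$ is $W\times\{\pm1\}$.
\end{thm}

The $\alpha_i$ form a basis of $\Lambda$, and after rescaling them their Gram matrix is the negative of the bilinear form of a Coxeter system. So $W$ is a Coxeter group acting by its geometric representation. For $3\leq k\leq n$ let $K_k=-3H+E_1+\dots+E_k$, a class of square $9-k$. For $3\leq k\leq8$ let $W_k$ be the group generated by the reflections in $\alpha_0,\dots,\alpha_{k-1}$. This is the Weyl group of the del Pezzo surface of degree $9-k$, and it fixes $K_k$. Each $W_k$ embeds in $W_8$, and
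\[
|W_3|=12,\qquad |W_6|=2^7\cdot3^4\cdot5,\qquad|W_8|=2^{14}\cdot3^5\cdot5^2\cdot7 .
\]

\begin{prop}\label{prop:core}
Let $\Gamma\leq W$ be finite. After conjugating $\Gamma$ in $W$, one of the following holds.
\begin{enumerate}
\item[(a)] There is a $\Gamma$-invariant orthogonal splitting $\Lambda=L\oplus D$ with $D\cong m\langle-1\rangle$, where either
\begin{itemize}
\item $L=\Z H$ with the trivial action, or
\item $L=\Z\{H-E_1,H-E_2\}$ and $\Gamma$ permutes these two classes, or
\item $L=\Z\{H,E_1,\dots,E_k\}$ with $3\leq k\leq8$, and $\Gamma$ acts on $L$ through $W_k$.
\end{itemize}
\item[(b)] $\Gamma$ fixes $f=H-E_1$ and some $K_k$. In this case put $L=\Z\{f,K_k\}$ and $D=f^\perp/\Z f\cong(n-1)\langle-1\rangle$.
\end{enumerate}
In both cases $L^\perp$ is negative definite and $\Lambda\otimes\Z[\frac12]\cong(L\oplus D)\otimes\Z[\frac12]$ as $\Gamma$-modules.
\end{prop}
\begin{proof}
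A finite subgroup of a Coxeter group is conjugate into a finite standard parabolic subgroup (Tits; see \cite[Appendix D]{davis}). So we may assume that $\Gamma$ is generated by the reflections in a set $I\subseteq\{\alpha_0,\dots,\alpha_n\}$ whose span is negative definite.

If $\alpha_0\notin I$, or $\alpha_2\notin I$, or $\alpha_k\notin I$ for some $3\leq k\leq\min(n,8)$, take the corresponding lattice $L$ in (a). Every element of $I$ lies in $L$ or in $L^\perp$, and (a) follows. In the second case $L^\perp$ has the orthogonal basis $H-E_1-E_2,E_3,\dots,E_n$.

Suppose that $I$ contains all of these roots. The span of the roots other than $\alpha_1$ contains the isotropic class $f$, so $\alpha_k\notin I$ for some $k\geq9$. The span of $\alpha_0,\dots,\alpha_8$ contains the isotropic class $K_9$, so $\alpha_1\notin I$. Hence $\Gamma$ fixes $f$ and $K_k$. Since $f\cdot K_k=-2$, the lattice $L$ has signature $(1,1)$ and determinant $-4$. After inverting $2$ we therefore have $\Lambda=L\oplus L^\perp$ and $L^\perp\cong f^\perp/\Z f$.
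\end{proof}

Given a finite group $G\leq\Diff^+(M_n)$, apply Proposition \ref{prop:core} to its projection to $W$. The resulting lattice $L$ is a core for $G$ of rank at most $9$, which we call a \emph{standard core}. If $G$ is $H^+$-trivial then it acts on $\Lambda$ through $W$.

\section{Finite group actions on $4$-manifolds}\label{sec:actions}

We write $M^G$ for the fixed set of $G$. The stabilizer of a point in a finite subgroup of $\Diff^+(M)$ embeds in $\SO(4)$ by its tangent representation. A finite $p$-subgroup of $\SO(4)$ normalizes a maximal torus \cite{BS}, so it has an abelian subgroup on two generators whose index divides $4$. Also, $\SO(4)$ does not contain $(\Z/2)^4$.

\subsection{Orbits of $p$-groups}

Put $\kappa=\chi(M)+\sigma(M)=2+2b^+(M)$. Let $z$ generate an $H^+$-trivial group of prime order. In the sum of the Lefschetz number and the $G$-signature of $z$, the traces on the negative part of $H^2$ cancel. The $G$-signature theorem \cite[Section 6]{AS} therefore gives
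\begin{equation}\label{eq:kappa}
\kappa=\sum_y\Big(1-\cot\frac{\theta_y}2\cot\frac{\theta'_y}2\Big)+\sum_F\Big(\chi(F)+e(F)\csc^2\frac{\theta_F}2\Big).
\end{equation}
Here $y$ runs over the isolated fixed points, with rotation angles $\theta_y,\theta_y'$, and $F$ runs over the fixed surfaces, with normal rotation angle $\theta_F$ and normal Euler number $e(F)$. If $z$ is an involution then $F$ may be nonorientable. To use \eqref{eq:kappa} we need to control the divisibility of $e(F)$.

\begin{lem}\label{lem:surface}
Let a finite $p$-group $T$ act smoothly, preserving orientation, on a closed oriented surface $\Sigma$. The action need not be effective, nor $\Sigma$ connected. Let $\xi$ be an equivariant complex line bundle on $\Sigma$. If $p^k$ divides the size of every orbit, then $p^{\lceil k/2\rceil}$ divides $2\deg\xi$.
\end{lem}
\begin{proof}
If the stabilizer of a component has index $p^i\leq p^k$, then its orbits on that component have sizes divisible by $p^{k-i}$, and $i+\lceil(k-i)/2\rceil\geq\lceil k/2\rceil$. So we may assume that $\Sigma$ is connected. Counting simplices in an invariant triangulation shows that $p^k\mid\chi(\Sigma)$.

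The kernel $C$ of the action on $\Sigma$ acts on the fibers of $\xi$, and hence on its sections, by a character $\psi$. Let $p^s$ be the least dimension of an irreducible complex representation of $T$ on which $C$ acts by $\psi$. Choose invariant holomorphic structures on $\Sigma$ and $\xi$. Then $p^s$ divides the dimensions of $H^0(\Sigma,\xi)$ and $H^1(\Sigma,\xi)$, so it divides $2\deg\xi+\chi(\Sigma)$ by Riemann--Roch. This proves the lemma if $s\geq\lceil k/2\rceil$.

Otherwise $k-s\geq\lceil k/2\rceil$. Since $p$-groups are monomial, our representation of dimension $p^s$ is induced from a character $\psi'$ of a subgroup $T'$ of index $p^s$. As $C$ acts by scalars, $C\leq T'$ and $\psi'|_C=\psi$. So $\xi\otimes\psi'^{-1}$ is equivariant for $T'/C$, which acts freely outside a finite set. This bundle has an invariant nowhere vanishing section on the complement of finitely many orbits. Hence $\deg\xi$ is an integral combination of sizes of $T'$-orbits, all of which are divisible by $p^{k-s}$.
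\end{proof}

\begin{prop}\label{prop:pgroups}
An $H^+$-trivial finite $p$-group $T\leq\Diff^+(M)$ has an orbit whose size divides $(12\kappa)^2$. Consequently it has an abelian subgroup on two generators whose index divides $4(12\kappa)^2$. If $p\nmid6\kappa$ then $T$ has a fixed point and is abelian on two generators.
\end{prop}
\begin{proof}
Assume that $T\neq1$. Let $p^k$ be the size of a smallest orbit and let $z\in T$ be central of order $p$. Then $T$ permutes the components of $M^z$ and preserves their rotation angles. Group the terms of \eqref{eq:kappa} by $T$-orbits.

An orbit of isolated points has size divisible by $p^k$. If $F$ is the union of an orbit of surfaces then $p^k\mid\chi(F)$. The group $T$ preserves the canonical orientation of the orientation double cover of $F$, and the normal bundle of $F$ pulls back to an equivariant complex line bundle of degree $2e(F)$. So $p^{\lceil k/2\rceil}\mid4e(F)$ by Lemma \ref{lem:surface}.

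For $p=2$ the trigonometric coefficients in \eqref{eq:kappa} are integers. For odd $p$ they lie in $(1-\zeta_p)^{-2}\Z[\zeta_p]$, where $\zeta_p=e^{2\pi i/p}$, so their $p$-adic valuations are at least $-2/(p-1)$. This bound is $-1$ for $p=3$ and is greater than $-1$ for $p\geq5$. Thus $p^{\lceil k/2\rceil}\mid12\kappa$ in all cases.
\end{proof}

At the primes $2$ and $3$ an invariant cohomology class gives sharper information.

\begin{lem}\label{lem:localization}
Let $T\leq\Diff^+(M)$ be a finite $p$-group fixing a class $x\in\Lambda$ with $p\nmid x\cdot x$.
\begin{enumerate}
\item If $p=2$ and $Z\leq T$ is a central elementary abelian subgroup, then $T$ preserves some component of $M^Z$. In particular $T\not\cong(\Z/2)^4$.
\item If $p=3$ and $x$ lifts to $H^2_T(M;\Z)$, then $T$ has a fixed point.
\end{enumerate}
\end{lem}
\begin{proof}
In the Serre spectral sequence of the Borel construction, the only obstruction to lifting $x$ is $d_3x\in H^3(T;\Z)$. We have $0=d_3(x^3)=3(x\cdot x)\,d_3x$ in $E_3^{3,4}\cong H^3(T;\Z)$. So $x$ also lifts in case (1). In both cases, therefore, $x=c_1(\xi)$ for a $T$-equivariant line bundle $\xi$.

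In case (2), assume that $T\neq1$ and let $Z$ be a central subgroup of order $3$. The localization formula for $Z$ with $\F_p$ coefficients (see \cite{AP}) reads
\[
x\cdot x=\sum_F\int_F\frac{c_1^Z(\xi)^2}{e^Z(\nu_F)},
\]
where $F$ runs over the components of $M^Z$ and $\nu_F$ is the normal bundle. Since $T$ centralizes $Z$, components in the same $T$-orbit contribute equally. Hence some $T$-invariant component $F$ has a nonzero contribution. This proves (1), and it proves (2) if $F$ is a point.

If $F$ is a surface in case (2), then $Z$ makes $\nu_F$ a $T$-equivariant complex line bundle, which orients $F$. The contribution of $F$ is an $\F_3$-linear combination of $\deg\xi|_F$ and $\deg\nu_F$. One of these degrees is thus prime to $3$, and $T$ fixes a point of $F$ by Lemma \ref{lem:surface}.
\end{proof}

\subsection{A trace formula}\label{sec:trace}

In this subsection $A\rtimes\langle g\rangle\leq\Diff^+(M)$ is finite, $A$ is a nontrivial elementary abelian $p$-group, and $g$ has order prime to $p$ and acts irreducibly on $A$. Let $m$ be the order of $g$ as an automorphism of $A$. Let $\K=\overline{\F}_p$ and let $\lambda$ be an eigenvalue of $g$ on $A\otimes\K$. It is a primitive $m$th root of unity.

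If $\mathfrak m$ is the augmentation ideal of $\K[A]$ then $\mathfrak m/\mathfrak m^2\cong A\otimes\K$. Since $g$ acts semisimply, we can choose $u\in\mathfrak m\setminus\mathfrak m^2$ with $gug^{-1}=\lambda u$. Note that $u^p=0$. Let $A'<A$ be a proper subgroup. By irreducibility the class of $u$ does not lie in $A'\otimes\K$. So the image of $u$ can be taken as one of the variables of the truncated polynomial algebra $\K[A/A']$. Hence
\begin{equation}\label{eq:free}
\K[A/A']\text{ is a free module over }\K[u]/(u^p).
\end{equation}

For a $\K[A\rtimes\langle g\rangle]$-module $V$, let $\widehat H^*(V)$ be the cohomology of the doubly infinite complex
\[
\cdots\longrightarrow V\xrightarrow{\ u\ }V\xrightarrow{u^{p-1}}V\xrightarrow{\ u\ }V\longrightarrow\cdots
\]
in which $u$ starts from the even degrees. We let $g$ act on the term of degree $2i$ by $\lambda^{-pi}g$ and on the term of degree $2i+1$ by $\lambda^{-pi-1}g$. This action commutes with the differentials.

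For a signed permutation module $D$, let $D_A$ be the span of those basis vectors that $A$ preserves up to sign. Then $A$ acts trivially on $D_A\otimes\K$, and \eqref{eq:free} gives $\widehat H^0(D\otimes\K)=D_A\otimes\K$.

Now take an invariant triangulation of $M$ in which the stabilizer of each simplex fixes it pointwise. Applying the construction above to the cochain complex $C^*(M;\K)$ gives a double complex, whose total cohomology we denote by $\widehat H^*(M)$. By \eqref{eq:free} the relative cochains of $(M,M^A)$ contribute nothing, so restriction is a $g$-equivariant isomorphism
\begin{equation}\label{eq:restrict}
\widehat H^*(M)\cong\widehat H^*(M^A).
\end{equation}

\begin{prop}\label{prop:trace}
Suppose that $p$ is odd, $m\geq3$ and $M^A\neq\emptyset$. Suppose also that $A\rtimes\langle g\rangle$ has a core $L$ on which $A$ acts trivially. Then
\begin{equation}\label{eq:trace}
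\tr(g|L)+\tr(g|D_A)=-(\zeta+\zeta^{-1})
\end{equation}
for some primitive $m$th root of unity $\zeta\in\C$. In particular $m\in\{3,4,6\}$.
\end{prop}
\begin{proof}
We first show that $g$ preserves no component of $M^A$. Along a component, the oriented tangent representation of $A$ is $\C_a\oplus\C_b$ for two characters $a,b$ that generate the dual group of $A$. The pair $(a,b)$ is unique up to interchange and simultaneous inversion. If $g$ preserved the component, it would transform $(a,b)$ by one of these four symmetries. Then $g^2$ would fix $a$ and $b$, contrary to $m\geq3$.

So $g$ permutes the summands of $\widehat H^2(M^A)$ that correspond to the components, and it preserves none of them. By \eqref{eq:restrict}, the Brauer character of $\widehat H^2(M)$ vanishes at $g$.

Next consider the spectral sequence $\widehat H^i(H^j(M;\K))\Rightarrow\widehat H^{i+j}(M)$. Its nonzero rows are $j=0,2,4$. Let $y$ be a vertex fixed by $A$ and let $B$ be its open star. Comparison with the spectral sequence of $y$ shows that no differential enters the row $j=0$. Comparison with that of the pair $(M,M\setminus B)$ shows that none leaves the row $j=4$. Thus the spectral sequence degenerates, and $\widehat H^2(M)$ has a $g$-invariant filtration with quotients
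\[
\widehat H^2(\K),\qquad\widehat H^0(\Lambda\otimes\K)=(L\oplus D_A)\otimes\K,\qquad\widehat H^{-2}(\K).
\]
The outer two are lines on which $g$ acts by $\lambda^{-p}$ and $\lambda^p$. Taking Brauer characters gives \eqref{eq:trace}. The left side of \eqref{eq:trace} is an integer, so $m\in\{3,4,6\}$.
\end{proof}

For $p=2$ the spectral sequence need not degenerate, but in the cases we need it has too few differentials. Write $\AGL_1(q)=\F_q\rtimes\F_q^\times$.

\begin{prop}\label{prop:affine}
Let $n\geq3$ and let $G\leq\Diff^+(M_n)$ be finite and $H^+$-trivial, with standard core $L$. Then $G$ does not contain $\AGL_1(8)$. If $G$ acts trivially on $L$, then it does not contain $\AGL_1(2^s)$ for any $s\geq4$.
\end{prop}
\begin{proof}
Suppose that $A\rtimes\langle g\rangle$ is such a subgroup, so that $g$ has order $m=2^s-1$ with $s\geq3$. Put $M=M_n$ and let $C=C^*(M;\K)$, with coboundary $\delta$. Since $p=2$, each group $\widehat H^i(M)$ is the homology of $C$ with respect to $\Delta=\delta+u$. So \eqref{eq:restrict} says that restriction gives $H(C,\Delta)\cong H^*(M^A;\K)$. Assign the \emph{weight} $i+j-2\in\Z/m$ to the $\lambda^i$-eigenspace of $g$ in $C^j$. Then $\Delta$ raises weights by $1$, and restriction preserves them.

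Using truncations, filter $C$ by invariant subcomplexes whose successive quotients have their $\delta$-cohomology in a single degree. We can take these cohomology groups, which we call \emph{layers}, to be the following, from bottom to top:
\begin{align*}
&H^0,\quad (L\oplus D)\otimes\K,\quad H^4&&\text{in case (a) of Proposition \ref{prop:core}},\\
&H^0,\quad \K f,\quad D\otimes\K,\quad(\Lambda/f^\perp)\otimes\K,\quad H^4&&\text{in case (b)}.
\end{align*}
The $\Delta$-homology of each quotient is the $u$-homology of its layer. The spectral sequence of this filtration shows that $H^*(M^A;\K)$ is obtained from
\[
V=H^0\oplus(L\otimes\K)\oplus(D_A\otimes\K)\oplus H^4
\]
by repeatedly taking homology. (In case (b), $L\otimes\K$ stands for the two trivial lines $\K f$ and $(\Lambda/f^\perp)\otimes\K$.) The first differential is $u$ acting on $L\otimes\K$, and each later one maps layers to strictly lower layers. All of them raise weights by $1$. The lines $H^0$ and $H^4$ have weights $-2$ and $2$.

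\emph{The case $s=3$.} A subgroup $(\Z/2)^3$ of $\SO(4)$ is conjugate to the diagonal subgroup. So each point of $M^A$ is isolated, and exactly one element of $A$ acts there as $-I_4$. Hence $g$ permutes $M^A$ freely, and all seven weights have the same multiplicity in $H^*(M^A;\K)$.

Let $v_i$ be the multiplicity of the weight $i$ in $V$, and let $c_i$ be the sum of the ranks of all differentials from weight $i$ to weight $i+1$. Then $v_i-c_i-c_{i-1}$ is independent of $i$, that is,
\[
c_{i+1}-c_{i-1}=v_{i+1}-v_i .
\]
Put $t=\tr(g|L)+\tr(g|D_A)$. The second term is nonnegative because $g$ has odd order. The first is positive: either $g$ acts trivially on $L$, or $L$ has rank $8$ or $9$ and the trace is $1$ or $2$. Since $L\oplus D_A$ is an integral representation, $(v_0,\dots,v_6)$ differs from $(t,0,1,0,0,1,0)$ by a constant vector. Therefore
\[
c_2=c_0+1=c_5+t+1=c_3+t+2\geq3 .
\]
On the other hand, a differential from weight $2$ to weight $3$ cannot involve $H^0$, nor the two lines of weight $0$ in case (b). So it either leaves $H^4$, or is $u$ acting on the weight $2$ part of $L\otimes\K$. Each of these spaces has dimension at most $1$. Thus $c_2\leq2$, a contradiction.

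\emph{The case $s\geq4$.} Now $M^A=\emptyset$, so all of $V$ must cancel. In particular $H^0$ is hit from weight $-3$. As $m\geq15$ and $g$ acts trivially on $L$, this weight can occur only in $D_A\otimes\K$. So the permutation matrix of $g$ on $D_A\otimes\K$ has an eigenvalue of order at least $m/3\geq5$, and $D_A$ has rank at least $5$. But $u$ is zero on $V$, and the layers not containing $D_A\otimes\K$ have total dimension at most $4$. So $V$ cannot cancel completely.
\end{proof}

\section{Nielsen realization problem for rational manifolds}\label{sec:proofs}

\subsection{The uniform Jordan theorem}\label{sec:jordan}

We use the following reduction, which depends on the classification of finite simple groups.

\begin{thm}[Mundet i Riera--Turull \cite{MT}]\label{thm:MT}
Let $\mathcal C$ be a set of finite groups that is closed under taking subgroups. Suppose that each member of the form $PQ$, with $P$ a normal Sylow subgroup and $Q$ a Sylow subgroup, has an abelian subgroup on $d$ generators whose index is at most a fixed constant. Then every member of $\mathcal C$ has an abelian subgroup on $d$ generators whose index is at most another fixed constant.
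\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:jordan}]
Here ``bounded'' means bounded in terms of $b$ alone. It suffices to find an abelian subgroup on two generators with bounded index, since we may then intersect its conjugates.

We may assume that our group preserves orientation. It then has a core of rank at most $6b+4$. This follows from Lemma \ref{lem:symplectic} and Proposition \ref{prop:core}, except for the rational manifolds with $b_2\leq3$, for which we take $L=\Lambda$. By Minkowski's bound for the finite subgroups of $\GL_r(\Z)$, a subgroup of bounded index acts trivially on the core.

So let $\mathcal C$ consist of the finite subgroups of $\Diff^+(M)$, for all $M$ with $b^+(M)\leq b$, that act trivially on some core. This set is closed under taking subgroups. Let $N$ be a common multiple of the numbers $4(12\kappa)^2$ with $1\leq\kappa\leq2+2b$. By Proposition \ref{prop:pgroups}, each group of prime power order in $\mathcal C$ has an abelian subgroup on two generators of index at most $N$.

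Let $P\rtimes Q\in\mathcal C$, where $P$ is a $p$-group, $Q$ is a $q$-group and $p\neq q$. We claim that $\overline Q=Q/C_Q(P)$ has bounded order.

If $p\mid N$, note that $P$ is generated by at most $2+\log_2N$ elements. So its Frattini quotient has bounded order. By coprimality $\overline Q$ acts faithfully on this quotient, and the claim follows.

If $p\nmid N$, then $p$ is odd, and $P$ is abelian on two generators and has a fixed point. The group $\overline Q$ acts faithfully and semisimply on the $p$-torsion subgroup of $P$. For $g\in Q$, apply Proposition \ref{prop:trace} to each $g$-irreducible summand $A$ of this subgroup. It shows that $g^{12}$ acts trivially. So $\overline Q$ is a $q$-subgroup of $\GL_2(\K)$ of exponent at most $4$. It has a diagonalizable subgroup of index at most $2$, whence $|\overline Q|\leq32$. This proves the claim.

Thus $P\times C_Q(P)$ has bounded index in $P\rtimes Q$, and it has an abelian subgroup on two generators of index at most $N^2$. Theorem \ref{thm:MT} finishes the proof.
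\end{proof}

\subsection{Simple groups and the Cremona group}\label{sec:simple}

On a rational manifold $\kappa=4$ and groups of odd order are $H^+$-trivial. So by Proposition \ref{prop:pgroups}, for $p\geq5$ every finite $p$-group of diffeomorphisms has a fixed point and is abelian on two generators. We write $p{:}m$ for the group $\Z/p\rtimes\Z/m$ with faithful action.

\begin{lem}\label{lem:frobenius}
Let $n\geq3$ and let $G\leq\Diff^+(M_n)$ be finite, with standard core $L$. Suppose that $G$ contains $A\rtimes\langle g\rangle\cong p{:}m$.
\begin{enumerate}
\item We have $m\in\{1,2,3,4,6\}$.
\item If $G$ acts trivially on $L$ and $3\mid m$, then $L=\Z H$ and $m=3$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is automatic for $p\leq7$. For $p\geq11$ the group $A$ acts trivially on $L$, because $p\nmid|W_8|$, and Proposition \ref{prop:trace} applies.

For (2), let $h\in\langle g\rangle$ have order $3$. Then \eqref{eq:trace} gives $\operatorname{rank}L+\tr(h|D_A)=1$. The trace is the number of basis vectors of $D_A$ that $h$ preserves up to sign. So $L$ has rank $1$ and there are no such vectors. Hence $\tr(g|D_A)=0$ too. If $m=6$, then \eqref{eq:trace} for $g$ would read $1=-1$.
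\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
The group $G$ has no subgroup of index $2$, so it preserves orientation and is $H^+$-trivial. For the first assertion we may blow up a free orbit and assume that $M=M_n$ with $n\geq3$. Let $L$ be a standard core. Either $G$ acts trivially on $L$, or its action on $L$ embeds it in some $W_k\leq W_8$.

We go through the classification of finite simple groups. Once a group is excluded, so is every group containing it. The facts about individual groups that we use are in \cite{atlas,GLS}.

\smallskip
\emph{Alternating groups.} The group $\Alt_8$ contains $\AGL_1(8)$. So Proposition \ref{prop:affine} excludes $\Alt_r$ for all $r\geq8$.

\smallskip
\emph{Lie type in characteristic $p\geq5$.} The Sylow $p$-subgroup is abelian on two generators, so $G=\PSL_2(p)$ or $\PSL_2(p^2)$. The order of $\PSL_2(p^2)$ does not divide $|W_8|$, so this group would act trivially on $L$. It has an element that acts irreducibly on a Sylow $p$-subgroup with order $(p^2-1)/2\geq12$, which contradicts Proposition \ref{prop:trace}.

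The group $\PSL_2(p)$ contains $p{:}\frac{p-1}2$, so $p\in\{5,7,13\}$ by Lemma \ref{lem:frobenius}(1). The group $\PSL_2(13)$ would act trivially on $L$ and contains $13{:}6$, which contradicts Lemma \ref{lem:frobenius}(2). This leaves $\Alt_5$ and $\PSL_2(7)$.

\smallskip
\emph{Lie type in characteristic $3$.} We count ${}^2G_2(3)'\cong\PSL_2(8)$ as a group of characteristic $2$, and we assume that $G$ is not $\PSL_2(9)\cong\Alt_6$. Then a Sylow $3$-subgroup of $G$ is not abelian on two generators, so it has no fixed point.

Suppose first that the order of the Schur multiplier $H^3(G;\Z)$ is prime to $3$. Then every invariant class lifts to $H^2_G(M;\Z)$ after multiplication by an integer prime to $3$. By Lemma \ref{lem:localization}(2), every invariant class has square divisible by $3$. Now inspect Proposition \ref{prop:core}. If $G$ acts trivially on $L$, then there is an invariant class whose square is prime to $3$, since $\det L$ is prime to $3$. So $G$ embeds in $W_k$ and $3\mid 9-k$. This forces $k=6$. Comparing orders gives $G=\mathrm{PSp}_4(3)\cong\PSU_4(2)$. This group contains $(\Z/2)^4$ and fixes the class $K_6$ of square $3$, which contradicts Lemma \ref{lem:localization}(1).

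The remaining groups whose multiplier has order divisible by $3$ are $G_2(3)$, $\Omega_7(3)$ and $\PSU_4(3)$. Each contains $\PSU_3(3)$, which has just been excluded.

\smallskip
\emph{Lie type in characteristic $2$.} For $q=2^s\geq8$, the groups $\PSL_2(q)$ and $\mathrm{Sz}(q)$ contain $\AGL_1(q)$. For $q\geq16$ their orders have a prime factor greater than $7$ by Zsigmondy's theorem, so they would act trivially on $L$. Proposition \ref{prop:affine} therefore excludes all of them. Every other simple group of Lie type over $\F_q$ contains $\PSL_2(q)$, so we may assume that $q\leq4$. Most of the remaining groups contain a group that has been excluded:
\begin{center}
\begin{tabular}{l|l}
group, with $q\in\{2,4\}$ & subgroup\\ \hline
$\PSL_r(q)$ $(r\geq4)$, \ $\Sp_{2r}(q)$ $(r\geq3)$, \ $\Omega^\pm_{2r}(q)$ $(r\geq4)$ & $\Alt_8$\\
$F_4(q)$, \ $E_6(q)$, \ ${}^2E_6(q)$, \ $E_7(q)$, \ $E_8(q)$ & $\Alt_8$\\
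$\Sp_4(4)$ & $\PSL_2(16)$\\
$G_2(q)'$, \ ${}^3D_4(q)$ & $\PSU_3(3)$\\
${}^2F_4(2)'$ & $\PSL_3(3)$\\
$\PSU_r(2)$ $(r\geq4)$ & $\PSU_4(2)$
\end{tabular}
\end{center}
Apart from $\PSL_2(4)\cong\Alt_5$, $\PSL_3(2)\cong\PSL_2(7)$ and $\Sp_4(2)'\cong\Alt_6$, this leaves $\PSL_3(4)$ and the groups $\PSU_r(4)$ with $r\geq3$. The latter all contain $\PSU_3(4)$.

Let $G$ be $\PSL_3(4)$ or $\PSU_3(4)$. Then $G$ has no nontrivial complex representation of dimension at most $9$, so it acts trivially on $L$. It contains $7{:}3$ or $13{:}3$ respectively, so it fixes a class of square $1$ by Lemma \ref{lem:frobenius}(2). As $\PSL_3(4)$ contains $(\Z/2)^4$, it is excluded by Lemma \ref{lem:localization}(1).

A Sylow $2$-subgroup $T$ of $\PSU_3(4)$ has center $Z\cong(\Z/2)^2$, with $T/Z\cong(\Z/2)^4$. By Lemma \ref{lem:localization}(1), $T$ preserves a component of $M^Z$. This component is a point or a circle, because $Z$ is not cyclic. If it is a point, the tangent representation of $Z$ is the sum of two distinct characters, each taken twice. Then $T\leq\mathrm S(\OO(2)\times\OO(2))$ is generated by three elements, which is false. If it is a circle, the kernel of the action of $T$ on it centralizes $Z$ in $\SO(3)$ and so equals $Z$. Then $(\Z/2)^4$ acts effectively on a circle, which is impossible.

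\smallskip
\emph{Sporadic groups.} The $21$ sporadic groups of order divisible by $11$ all contain $11{:}5$. The groups $J_3$, $\mathit{He}$, $\mathit{Ru}$ and $\mathit{Th}$ contain $19{:}9$, $17{:}8$, $29{:}14$ and $31{:}15$ respectively. All of these are excluded by Lemma \ref{lem:frobenius}(1). The last group, $J_2$, contains $\PSU_3(3)$. This proves the first assertion.

\smallskip
\emph{The group $\Alt_7$.} Now let $G=\Alt_7$ act on the original manifold $M$. It contains $7{:}3$ and a subgroup $A\rtimes\langle g\rangle\cong5{:}4$. If $b_2(M)\leq3$, then $G$ acts trivially on the core $L=\Lambda$, and \eqref{eq:trace} for $5{:}4$ gives $b_2(M)=0$. So $M=M_n$ with $n\geq3$.

We claim that the standard core can be taken to be $\Z H$. If $G$ acts trivially on $L$, this is Lemma \ref{lem:frobenius}(2). Otherwise $G\leq W_k$ with $k=7$ or $8$. The only nontrivial irreducible representation of $\Alt_7$ of dimension at most $8$ has dimension $6$. So $G$ fixes a subspace of codimension $6$ in the root space, and it lies in a parabolic subgroup of $W_k$ of rank $6$. Having order divisible by $7$, this subgroup has type $A_6$. All such parabolic subgroups are conjugate to the one permuting $E_1,\dots,E_7$, which fixes $H$. The claim follows.

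Now \eqref{eq:trace} for $5{:}4$ gives $\tr(g|D_A)=-1$. So some basis vector $e$ of $D=H^\perp$ is fixed by $A$ and satisfies $ge=-e$. The stabilizer of $\{\pm e\}$ contains $5{:}4$, and it is a proper subgroup because it has a nontrivial sign character. The proper subgroups of $\Alt_7$ of index less than $21$ are isomorphic to $\Alt_6$ or $\PSL_2(7)$, and neither contains $5{:}4$. Hence $n\geq21$. Finally, every invariant class $c$ satisfies $c\cdot e=0$. So $c$ is not characteristic, and it is not the first Chern class of a $\mathrm{spin}^c$ structure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cremona}]
The groups in the final list embed in $\Cr_2(\C)$. Those of the first kind embed in $(\C^\times)^2$, and those of the third kind embed in $\PGL_3(\C)$. Those of the second kind embed in $(\C^\times)^2\rtimes\GL_2(\Z)$: take a matrix of determinant $1$ and order $m$, and one of its eigenlines in the $p$-torsion of the torus. A finite subgroup of $\Cr_2(\C)$ acts holomorphically on a smooth rational surface \cite{DI}, and it acts faithfully on homology after blowing up a free orbit.

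Conversely, suppose that $G\leq\Diff^+(M_n)$, where we may assume that $n\geq3$. The second and third kinds are covered by Lemma \ref{lem:frobenius} and Theorem \ref{thm:simple}. Let $|G|$ be prime to $6$ and let $P$ be a Sylow $p$-subgroup. It is abelian on two generators, so $N_G(P)/C_G(P)$ embeds in $\GL_2(\F_p)$ and has order prime to $6p$. For $p=5$ or $7$ it is therefore trivial. For $p\geq11$ the group $P$ acts trivially on a standard core. Proposition \ref{prop:trace} then shows that $N_G(P)/C_G(P)$ has exponent dividing $12$, so again it is trivial. By Burnside's transfer theorem $G$ has a normal $p$-complement for every $p$. Hence $G$ is the product of its Sylow subgroups.
\end{proof}

\subsection{Topological Nielsen realization}\label{sec:top}

Let a finite group $G$ act smoothly, preserving orientation, on a closed oriented $4$-manifold $Y$, which need not be connected. The action is \emph{pseudofree} if each $g\neq1$ has finitely many fixed points. In that case put
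\[
\tau_Y(g)=\sum_{y\in Y^g}\Big(1-\cot\frac{\theta_y}2\cot\frac{\theta'_y}2\Big).
\]
As in \eqref{eq:kappa}, this is the sum of the Lefschetz number and the $G$-signature of $g$. It equals $4$ for an $H^+$-trivial action on a rational manifold. The next proposition says that in the topological category there is no other condition on the fixed point data.

\begin{prop}\label{prop:top}
Suppose that $G\neq1$ acts pseudofreely on $Y$ with $\tau_Y(g)=4$ for all $g\neq1$. Then $G$ has an orientation-preserving, locally linear action on some $M_n$ that is faithful on homology.
\end{prop}
\begin{proof}
\emph{Step 1: a simply connected manifold.} Remove from $Y$ an invariant union of small open balls around the points with nontrivial stabilizer. The quotient of what remains is a compact oriented manifold with a map to $BG$. By surgeries on $0$-spheres and circles in its interior, turn it into a connected manifold $V$ for which $\pi_1(V)\to G$ is an isomorphism. Gluing the balls back onto the universal cover of $V$ gives a closed, simply connected, smooth $G$-manifold $X$ with $\tau_X=\tau_Y$ and $H_2(X;\Z)=\pi_2(V)$.

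For $g\neq1$ we have $2+2\tr(g|H^+(X))=4$. So the character of $H^+(X)$ equals $1$ away from the identity, and $H^+(X)\cong\R\oplus\R[G]^k$ for some $k\geq0$.

\emph{Step 2: a free hyperbolic summand.} Let $F=\Z[G]^k$, with the standard positive definite form $B_0$. Rational $G$-maps are dense among real ones, so there is a $G$-map $\phi\colon F\to H_2(X;\Z)$ that pulls the intersection form back to a positive definite form $B$. For a linear form $\ell$ on $F$, put
\[
B_\ell(x,x')=\sum_{g\in G}\ell(g^{-1}x)\,\ell(g^{-1}x').
\]
For a large integer $c$, the rational form $(c^2B-B_0)/|G|$ is positive definite, so it is a sum of squares of rational linear forms $\ell_i$. Summing over $G$ gives $c^2B=B_0+\sum B_{\ell_i}$. Multiply by a square to clear denominators, and note that $B_0$ is itself a sum of forms $B_\ell$ with $\ell$ integral. After replacing $\phi$ by a multiple, we obtain
\[
B=B_0+B_{\ell_1}+\dots+B_{\ell_r}\qquad\text{with all }\ell_i\text{ integral.}
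\]

Replace $V$ by its connected sum with $r+2k+1$ copies of $\overline{\CP^2}$, and change $X$ accordingly. This adds to $H_2(X;\Z)$ a free $\Z[G]$-module with generators $\epsilon_0,\dots,\epsilon_r$ and $\epsilon_j',\epsilon_j''$ $(1\leq j\leq k)$, whose translates are pairwise orthogonal classes of square $-1$. The $G$-map
\[
x\longmapsto\phi(x)+\sum_{i=1}^r\sum_{g\in G}\ell_i(g^{-1}x)\,g\epsilon_i
\]
pulls the intersection form back to $B_0$. Let $x_1,\dots,x_k$ be the images of the generators of $F$, and put $a_j=x_j-\epsilon_j'$ and $b_j=x_j-\epsilon_j''$. For the $\Z[G]$-valued intersection form on $\pi_2(V)$ we then have
\[
\langle a_i,a_j\rangle=\langle b_i,b_j\rangle=0,\qquad\langle a_i,b_j\rangle=\delta_{ij}.
\]

\emph{Step 3: surgery.} An immersed sphere $a$ with Wall self-intersection $\mu$ and normal Euler number $e$ satisfies $\langle a,a\rangle=\mu+\bar\mu+e$. Since $V$ is oriented, $\mu$ is determined by $\mu+\bar\mu$. So after adding local kinks, the $a_j$ and $b_j$ are represented by framed immersed spheres with $\mu=0$.

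Finite groups are good, so the sphere embedding theorem applies (Freedman--Quinn \cite{FQ}; see \cite{PRT} for the dual spheres). It represents $a_1,\dots,a_k$ by disjoint, locally flat, framed embedded spheres that have geometrically dual immersed spheres. Because of the duals, surgery on the $a_j$ does not change $\pi_1(V)$. It turns $X$ into a closed, simply connected topological manifold $X'$. The group $G$ acts on $X'$ freely outside the balls and linearly on each ball, so the action is locally linear.

The intersection lattice of $X'$ is the orthogonal complement of all translates of the $a_j$ and $b_j$. Hence $b^+(X')=1$. This lattice contains the translates of $\epsilon_0$, so it is odd and $G$ acts faithfully on it. The Kirby--Siebenmann invariant of $X'$ vanishes, because $X'$ is cobordant to the smooth manifold $X$. By Freedman's classification \cite{FQ}, $X'$ is homeomorphic to some $M_n$.
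\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The group $G=\PSL_2(p)$ has cyclic subgroups $P$, $C_+$ and $C_-$ of orders $p$, $(p+1)/2$ and $(p-1)/2$. Every nontrivial element lies in exactly one conjugate of exactly one of them. Each $C_\pm$ has index $2$ in its normalizer, and $N_G(P)/P$ acts faithfully on $P$ as the group of nonzero squares modulo $p$.

Let $C_\pm$ act on $S^4\subset\C^2\oplus\R$ by scalars on $\C^2$, so that $\tau_{S^4}=2$. For a pseudofree $P$-manifold $Z$, consider
\[
Y=(G\times_{C_+}S^4)\sqcup(G\times_{C_-}S^4)\sqcup(G\times_PZ).
\]
This action is pseudofree, and $\tau_Y(g)=4$ for each nontrivial $g$ of order prime to $p$. Put $t(Z)=\sum_{1\neq h\in P}\tau_Z(h)$. Since $\tau_Z(h)=\tau_Z(h^{-1})$ and $-1$ is not a square modulo $p$, we have $\tau_Y(g)=t(Z)/2$ for each $g$ of order $p$. By Proposition \ref{prop:top} it suffices to find $Z$ with $t(Z)=8$.

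The scalar action of $P$ on $S^4$ has $t(S^4)=2(p-1)$. Next let $\Sigma\subset\CP^2$ be the Fermat curve of degree $p$, and let $\rho$ multiply one coordinate by $\zeta_p$. Then $\rho$ has $p$ fixed points on $\Sigma$, each with rotation angle $2\pi/p$. Let $Z_a$ be $\Sigma\times\Sigma$, with a generator of $P$ acting by $(\rho,\rho^a)$. Then
\[
t(Z_a)=p^2(p-1-S_a),\qquad\text{where}\quad S_a=\sum_{j=1}^{p-1}\cot\frac{\pi j}p\cot\frac{\pi aj}p .
\]
As $p\equiv2\pmod3$, the reciprocity law for Dedekind sums (see \cite{HZ}) gives the integers
\[
S_1=\frac{(p-1)(p-2)}3,\qquad S_3=\frac{(p-2)(p-5)}9 .
\]
In particular $t(Z_1)<0<t(S^4)$. The values of $t$ on disjoint unions of copies of $S^4$, $Z_1$ and $Z_3$ are closed under addition and take both signs. So they form a subgroup $d\Z$ of $\Z$, with $d\mid2(p-1)$. An odd prime dividing $d$ would divide both $p-1$ and $S_3$. This is impossible, since $9S_3\equiv4\pmod{p-1}$. Thus $d$ is a power of $2$, and $d\mid4$ because $p\equiv3\pmod4$. Hence $t$ takes the value $8$.
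\end{proof}

\end{document}
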